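\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{se}[theorem]{}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\f}{\varphi}
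\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Products of theta forms and free quotients]{Products of theta forms and \\ free quotients of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} \noindent We bound the irregularity of the low-dimensional varieties onto which a congruence ball quotient can map, independently of the level.

Consider a congruence lattice in $\PU(n,1)$ defined by a hermitian form over a CM field of degree $2d$. The main result says that, for $2k\leq n$, any $k$ linearly independent holomorphic $1$-forms of the same CM type on the ball quotient have non-zero wedge product. No Hecke translation is required.

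It follows that for $n\geq 4$, a curve dominated by the ball quotient has genus at most $2^{d-1}$, and a free quotient of the lattice has rank at most $2^{d-1}$. In particular, no congruence subgroup of a Picard modular group in dimension $n\geq 4$ surjects onto a non-abelian free group, although these groups have unbounded first Betti numbers.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The \emph{corank} of a finitely generated group is the largest rank of a free group onto which it surjects. For the fundamental group of a compact K\"ahler manifold, corank $s\geq 2$ forces a surjective holomorphic map to a curve of genus at least $s$ \cite{Catanese}. Lubotzky \cite{Lubotzky} has shown that in every dimension, the standard arithmetic lattices in $\SO(n,1)$ have congruence subgroups of corank at least two. It is a long-standing problem to decide what happens for $\PU(n,1)$, that is, which quotients of the complex ball $\B^n$ map onto curves of genus at least two. Examples of dimension two go back to Livn\'e \cite{Livne} and Hirzebruch \cite{Hirzebruch}, and Deraux \cite{Deraux} found one of dimension three while classifying forgetful maps between Deligne--Mostow quotients. On the negative side, Koziarz and Mok \cite{KoziarzMok} proved that such a map from a compact ball quotient of dimension $n\geq 2$ is never a submersion. This paper deals with arbitrary maps from \emph{congruence} quotients of dimension $n\geq 4$.

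\medskip

Let $E$ be a CM field of degree $2d$, and let $V$ be a hermitian space over $E$ that has signature $(n,1)$ at one infinite place and is definite at the others. A \emph{congruence lattice of simplest type} is a lattice $\Gamma\subset\PU(n,1)$ that contains the image of a congruence subgroup of $\SU(V)$. We write $X_\Gamma=\Gamma\backslash\B^n$. It is compact unless $d=1$. The lattices with $d=1$ are commensurable with the Picard modular groups, and up to commensurability they account for all non-uniform arithmetic lattices in $\PU(n,1)$, $n\geq 2$.

The first Betti number gives no useful bound on the corank. Kazhdan \cite{Kazhdan} and Shimura \cite{Shimura} constructed holomorphic $1$-forms on $X_\Gamma$ from theta series, and the number of independent ones grows with the level. A map to a curve of genus at least two amounts to two independent $1$-forms with vanishing wedge product, so what matters is the multiplicative structure. Clozel \cite{Clozel} and Venkataramana \cite{Venkataramana} proved that products become non-zero \emph{after a suitable Hecke translation} of the factors. In the same spirit, the Albanese map is an immersion at sufficiently deep level (\cite{Eyssidieux}, \cite{LIP}). These results provide many non-zero products, but they do not exclude vanishing ones; indeed, they also hold for $n=2$.

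Our main result excludes them. Every holomorphic $1$-form on $X_\Gamma$ is a sum of forms that have a \emph{type} (Definition \ref{deftype}). There are $2^{d-1}$ types, corresponding to the CM types of $E$ that contain a given embedding. For $d=1$ there is only one, and the condition on types below is empty.

\begin{introtheorem}[= Theorem \ref{wedge2}] \label{wedge}
Let $2\leq k\leq n/2$. If $\omega_1,\dots,\omega_k$ are linearly independent $1$-forms of the same type on a congruence quotient of $\B^n$ of simplest type, then
$$\omega_1\wedge\dots\wedge\omega_k\neq 0.$$
\end{introtheorem}

The first application is to the irregularity $q(Z)=\dim H^0(Z,\Omega^1_Z)$ of the varieties dominated by $X_\Gamma$.

\begin{introtheorem}[= Theorem \ref{irreg2}] \label{irreg}
Let $\Gamma\subset\PU(n,1)$ be a congruence lattice of simplest type, and let $X_\Gamma\dashrightarrow Z$ be a dominant rational map to a smooth projective variety of dimension $r\geq 1$. If $n\geq 2r+2$, then
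$$q(Z)\leq 2^{d-1}\,r.$$
In particular, for $n\geq 4$, a curve dominated by $X_\Gamma$ has genus at most $2^{d-1}$.
\end{introtheorem}

The bound does not involve the level, the hermitian form or the discriminant of $E$. In group-theoretical terms, it gives the following.

\begin{introtheorem}[= Theorem \ref{cork2}] \label{cork}
For $n\geq 4$, every congruence lattice $\Gamma\subset\PU(n,1)$ of simplest type satisfies
$$\corank(\Gamma)\leq 2^{d-1}.$$
\end{introtheorem}

For non-uniform congruence lattices in dimension at least four, this settles the problem, with an answer opposite to the real hyperbolic one.

\begin{introcorollary}[= Corollary \ref{picard2}] \label{picard}
Let $\Gamma$ be a non-uniform congruence lattice in $\PU(n,1)$, with $n\geq 4$. Then $X_\Gamma$ has no non-constant rational map to a curve of genus at least two. Every homomorphism from $\Gamma$ to a free group, or to the fundamental group of a closed orientable surface of genus at least two, has cyclic image.
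\end{introcorollary}

We do not solve the problem for all lattices. Non-congruence subgroups are not covered, and for $d\geq 2$ our bounds leave room for curves of small genus.

\medskip

Here is the idea of the proof. For Siegel modular forms, one shows that a product is non-zero by looking at an extreme Fourier coefficient. To do the same for $k$ theta series, one would want an isotropic subspace of $V$ of dimension $k$. There is none, but for $n\geq 2k$ such a subspace exists at every \emph{finite} place. We use these local subspaces to define substitutes for Fourier coefficients, and the Siegel--Weil formula to show that they vanish whenever the form does. A leading term argument then produces a non-zero coefficient of the wedge product.

Two deep results are used as input. One is the Siegel--Weil formula in its range of absolute convergence \cite{Weil}. The other is the description of $H^1$ by theta series, due to Gelbart and Rogawski \cite{GR} for $n=2$, to Bergeron, Millson and Moeglin \cite{BMM} in the compact case, and to Liu \cite{Liu} in the form that we need. Computing norms of theta lifts by doubling is the method of Rallis \cite{Rallis}, which J.-S.~Li \cite{Li} applied to the non-vanishing of cohomology. Separating theta lifts by the characters of a unipotent subgroup is an idea from Howe's theory of rank \cite{Howe}.

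\section{Theta forms on the ball} \label{theta}

\begin{se} \label{notation}
Let $F$ be a totally real field of degree $d$, with adele ring $\A=F_\infty\times\A_f$, and let $E/F$ be a totally imaginary quadratic extension. Write $E^1$ for the group of elements of norm one. Let $(V,h)$ be a hermitian space over $E$ of dimension $n+1$, of signature $(n,1)$ at an infinite place $\tau$ and positive definite at the other infinite places. We assume $n\geq 3$ throughout the proofs.

Put $G=\SU(V)$, and let $\B^n$ be the ball of negative lines in $V_\tau$. Choose a base point $V_\tau=V_+\oplus V_-$, where $V_-$ is a negative line. Let $K_\infty\subset G(F_\infty)$ be its stabilizer and $T=\Hom(V_-,V_+)$ its holomorphic tangent space. Orthonormal bases of $V_\pm$ give a basis $dz_1,\dots,dz_n$ of $T^*$.

The quotients $X_\Gamma$ are normal quasi-projective varieties. By a holomorphic $1$-form on $X_\Gamma$ we mean one that is regular on a smooth projective model. We identify it with its pull-back to $\B^n$.
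\end{se}

\begin{se} \label{weil}
Fix a non-trivial character $\psi$ of $\A/F$, and $\delta\in E^\times$ with $\bar\delta=-\delta$. From now on, a \emph{space} is a \emph{totally positive definite} hermitian space $(W,b)$ over $E$, and a \emph{line} is a space of dimension one. We write $\U(W)$ for the group of $E$-linear isometries of $W$.

The $F$-vector space $V\otimes_EW$ carries the symplectic form $\tr_{E/F}(\delta\cdot h\otimes b)$. Let $H_W$ be its Heisenberg group. Let $S_W$ be the space of smooth functions on $H_W(F)\backslash H_W(\A)$ with central character $\psi$, with the $L^2$ inner product for the invariant probability measure. This is the space of smooth vectors of the Schr\"odinger representation, and it factors as $S_W=S_{W,\infty}\otimes S_{W,f}$. Evaluation at the identity is the \emph{theta functional} $\Theta\colon S_W\to\C$. We use the following standard facts (\cite{MVW}, \cite{Kudla}, \cite{GR}).
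\begin{enumerate}
\item[(a)] The Weil representation restricts to a unitary action of $G(\A)$ on $S_W$, and $G(F)$ preserves $\Theta$. The splitting of the metaplectic cover used here is unique, because the groups $G(F_v)$ have no non-trivial continuous characters.
\item[(b)] By transport of structure, an isometry $\gamma\colon W\to W'$ induces a unitary map $\gamma\colon S_W\to S_{W'}$. It preserves $\Theta$, commutes with $G(\A)$, and is a tensor product of local intertwining operators.
\item[(c)] Multiplication of functions gives a $G(\A)$-equivariant map $S_W\otimes S_{W'}\to S_{W\perp W'}$, compatible with $\Theta$ and with isometries. It induces an isomorphism on the finite parts.
\end{enumerate}
\end{se}

\begin{se} \label{fock}
At the infinite places we use the Fock model (\cite{BW}, Chapter VIII). For a line $\ell$, the $K_\infty$-finite vectors of $S_{\ell,\infty}$ form a polynomial ring. It has $n$ variables $u_1,\dots,u_n$ that come from $V_+$, one variable that comes from $V_-$, and $n+1$ variables for each of the other infinite places.

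For one of the two signs of the imaginary number $\tau(\delta)$, the span of the $u_p$ is isomorphic to $T$ as a representation of $K_\infty$, and for the other sign it is isomorphic to $\overline T$. We call $\delta$ \emph{admissible} in the first case. Then
\begin{equation} \label{Ktype}
(S_{\ell,\infty}\otimes T^*)^{K_\infty}=\C\cdot\sum_{p=1}^n u_p\,dz_p \qquad\text{and}\qquad (S_{\ell,\infty}\otimes \overline T^*)^{K_\infty}=0.
\end{equation}
Indeed, invariance under $\SU(n+1)$ forces degree zero at the definite places. Since $n\geq 3$, invariance under $\SU(n)$ forces degree one in the $u_p$ and rules out $\overline T^*$. The centre of $K_\infty$ then determines the degree in the remaining variable. If $\delta$ is not admissible, the roles of $T^*$ and $\overline T^*$ are exchanged.

Assume that $\delta$ is admissible, and let $W$ be a space of dimension $j\leq n$. An orthonormal basis of $W_\tau$ gives variables $u_{pi}$, for $p\leq n$ and $i\leq j$. Put
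$$D_W=\C\cdot\bigwedge_{i=1}^j\Big(\sum_{p=1}^n u_{pi}\,dz_p\Big)\subset S_{W,\infty}\otimes\Lambda^jT^*,\qquad M_W=D_W\otimes S_{W,f}.$$
The coefficients of the generator of $D_W$ are the maximal minors of the matrix $(u_{pi})$. Since $W$ is definite at all infinite places, isometries act in the Fock model by linear substitutions, up to a scalar. Hence $D_W$ does not depend on the basis, and an isometry $W\to W'$ maps $M_W$ onto $M_{W'}$. Moreover, if $\dim W+\dim W'\leq n$, then \ref{weil}(c) and the exterior product give an isomorphism
$$\wedge\colon M_W\otimes M_{W'}\longrightarrow M_{W\perp W'}.$$
This product is associative and graded commutative.
\end{se}

\begin{definition} \label{deftype}
Let $\M^j=\bigoplus_W M_W$, the sum over the spaces of dimension $j$. For $\Phi=(\Phi_W)\in\M^j$, define
$$\theta(\Phi)\colon G(F)\backslash G(\A)\to\Lambda^jT^*,\qquad \theta(\Phi)(g)=\sum_W\Theta(g\Phi_W).$$
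Its restriction to $G(F_\infty)$ is a $(j,0)$-form on $\B^n$, invariant under a congruence subgroup. By strong approximation this form determines $\theta(\Phi)$, and we identify the two. We say that a $1$-form is \emph{of type $\delta$} if it equals $\theta(\f)$ for some $\f\in\M^1$.
\end{definition}

Multiplying $\delta$ by a totally positive element of $F$ only rescales the lines. So there are $2^{d-1}$ types, given by the signs of $\delta$ at the infinite places other than $\tau$. By \ref{weil}(b) and (c),
\begin{equation} \label{mult}
\theta(\gamma\Phi)=\theta(\Phi)\qquad\text{and}\qquad\theta(\Phi\wedge\Phi')=\theta(\Phi)\wedge\theta(\Phi').
\end{equation}

We now quote the description of the first cohomology group. It can be found in Section 4.2 of \cite{Liu}; see Proposition 4.13 and its proof, and Theorem 4.15. Compare also \cite{GR} and \cite{BMM}.

\begin{theorem}[Liu] \label{liu}
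Let $K\subset\U(V)(\A_f)$ be a sufficiently small compact open subgroup. Let $\mathrm{Sh}_K$ be the canonical model over $E$ of the Shimura variety $\U(V)(F)\backslash(\B^n\times\U(V)(\A_f)/K)$, toroidally compactified if $d=1$. Identify $H^1(\mathrm{Sh}_K,\C)$ with the space of sums of holomorphic and antiholomorphic $1$-forms. Then
$$H^1(\mathrm{Sh}_K,\C)=\bigoplus_\mu H_\mu,$$
where $\mu$ runs through conjugate symplectic Hecke characters of $E$ of weight one, and the following hold.
\begin{enumerate}
\item[\textup{(i)}] The components of the forms in $H_\mu$ are sums of theta lifts of automorphic characters of unitary groups of one-dimensional skew-hermitian spaces. The signs of these skew-hermitian spaces at the infinite places are determined by the infinity type of $\mu$.
\item[\textup{(ii)}] Under an identification $\C\cong\overline{\Q}_p$, the absolute Galois group of $E$ acts on $H_\mu$ through the character attached to the algebraic Hecke character $\mu|\cdot|_E^{-1/2}$.
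\end{enumerate}
\end{theorem}

Other normalizations replace $\mu$ by its inverse, which makes no difference below. Part (ii) is only needed when $d\geq 2$.

\begin{corollary} \label{graded}
Let $f\colon X_\Gamma\dashrightarrow Z$ be a dominant rational map to a smooth projective variety, where $\Gamma$ is a congruence lattice attached to $V$. Then $f^*H^0(Z,\Omega^1_Z)$ is spanned by forms each of which has a type.
\end{corollary}

\begin{proof}
After shrinking $\Gamma$, we may assume that $X_\Gamma$ is a dense open subset of a geometric component $X$ of some $\mathrm{Sh}_K$. Put $P=f^*H^0(Z,\Omega^1_Z)$. Then $P\oplus\overline P$ is the first cohomology group of a quotient of the Albanese variety of $X$. Both $X$ and the abelian subvarieties of its Albanese variety are defined over number fields. Hence $P\oplus\overline P\subset H^1(\mathrm{Sh}_K,\C)$ is stable under an open subgroup of the Galois group.

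Galois characters attached to Hecke characters of different infinity types remain different on every open subgroup. So by \ref{liu}(ii), $P\oplus\overline P$ is spanned by forms $\omega$ that each involve only one infinity type.

Let $\omega$ be such a form. The theta lift of a character is an integral over the compact group $E^1\backslash E^1(\A)$, so its restriction to $G(\A)$ is again of the form $g\mapsto\Theta(g\Phi)$. By \ref{liu}(i), there is a single $\delta$ such that all components of $\omega$ are sums of such functions, with $\Phi\in S_\ell$ for various lines $\ell$. Now average over $K_\infty$ and use (\ref{Ktype}). If $\delta$ is admissible, then $\omega$ is of type $\delta$; it is then a $(1,0)$-form and lies in $P$. Otherwise $\omega$ is a $(0,1)$-form and lies in $\overline P$.
\end{proof}

\section{An inner product formula} \label{inner}

In Sections \ref{inner}--\ref{leading}, an admissible $\delta$ is fixed. Adelic quotients carry their invariant probability measures.

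\begin{se} \label{SW}
Let $W$ be a space of dimension $j$, and put $W^\square=(W,b)\perp(W,-b)$. This hermitian space is split. The representation $S_{W^\square}$ is defined as in \ref{weil}. In its Schr\"odinger model it is the Schwartz space of $V(\A)^j$, on which $\U(V)(\A)$ acts linearly, and $\Theta$ is summation over $V^j$. For a maximal isotropic subspace $L\subset W^\square$, put
$$\Theta_L(\Psi)=\int_{(V\otimes L)(F)\backslash(V\otimes L)(\A)}\Theta(x\Psi)\,dx,$$
where $x$ acts through the Heisenberg group. In the Schr\"odinger model attached to $L$, this is the value of $\Psi$ at the origin.

The \emph{Siegel--Weil formula} (\cite{Weil}, Th\'eor\`eme 5; see also \cite{Ichino}) states that if $\dim V>2j$, then
\begin{equation} \label{sw}
\int_{\U(V)(F)\backslash\U(V)(\A)}\ \sum_{x\in V^j}\Psi(g^{-1}x)\,dg=\sum_L\Theta_L(\Psi),
\end{equation}
and both sides converge absolutely. The right hand side is the value of the Siegel Eisenstein series at the identity.
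\end{se}

The following consequence is a form of the Rallis inner product formula (\cite{Rallis}, \cite{Li}).

\begin{proposition} \label{rallis}
Let $W$ be a space of dimension $j\leq n/2$. For $\Phi,\Phi'\in M_W$, we have
$$\int_{G(F)\backslash G(\A)}\langle\theta(\Phi)(g),\theta(\Phi')(g)\rangle\,dg=\sum_{\gamma\in\U(W)}\langle\gamma\Phi,\Phi'\rangle,$$
and the series converges absolutely.
\end{proposition}

\begin{proof}
We first check that $\U(V)$ may be replaced by $G$ in (\ref{sw}). By Fourier inversion on the compact group $E^1\backslash E^1(\A)$, it suffices to show that the integral in (\ref{sw}) vanishes when a factor $\chi(\det g)$ is inserted, for a character $\chi\neq 1$.

Unfold the integral along the orbit of a point $x\in V^j$. The orthogonal complement of the components of $x$ has dimension greater than $\frac12\dim V$, so it contains an anisotropic vector. Hence the stabilizer $\U_x$ of $x$ contains a copy of $E^1$ on which the determinant is the identity. Thus $\chi\circ\det$ is non-trivial on $\U_x(\A)$, and the inner integral over $\U_x(F)\backslash\U_x(\A)$ is zero.

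Now let $\Phi,\Phi'\in S_W$, and apply the formula for $G$ to $\Psi=\Phi\otimes\overline{\Phi'}$. The integrand is $\Theta(g\Phi)\overline{\Theta(g\Phi')}$. Since $W$ is anisotropic, the maximal isotropic subspaces of $W^\square$ are the graphs of the elements $\gamma\in\U(W)$. For such a graph $L$, the definition of the inner product gives $\Theta_L(\Psi)=\langle\gamma\Phi,\Phi'\rangle$. Summing over an orthonormal basis of $\Lambda^jT^*$ gives the statement for $M_W$.
\end{proof}

\section{Fourier coefficients at the finite places} \label{fourier}

Fix an integer $k$ with $2\leq k\leq n/2$.

\begin{se} \label{mixed}
At a finite place $v$ of $F$, every hermitian space of dimension at least three splits off a hyperbolic plane. Since $\dim V\geq 2k+1$, we can therefore write
$$V_v=(I_v\oplus I_v^*)\perp V_{0,v},$$
where $I_v\cong E_v^k$ and $I_v^*$ are totally isotropic and dual to each other. For almost all $v$, we choose the decomposition and the basis of $I_v$ compatibly with a fixed lattice in $V$. Put $I=E^k$, embedded diagonally in the restricted product of the $I_v$. Note that $I$ is \emph{not} a subspace of $V$.

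By the Stone--von Neumann theorem, these decompositions give the \emph{mixed model} (\cite{MVW}, Chapter 2)
$$M_W=C_c^\infty\big((I\otimes_EW)(\A_f)\big)\otimes N_W,$$
where the multiplicity space $N_W$ is an inner product space. So we can view an element of $M_W$ as a locally constant, compactly supported function on $(I\otimes W)(\A_f)=W(\A_f)^k$ with values in $N_W$. The inner product is given by integration against a Haar measure.

The construction is functorial in $W$. An isometry $\gamma\colon W\to W'$ induces an isomorphism $\gamma\colon N_W\to N_{W'}$, which is unitary if $W=W'$. There are also associative and graded commutative isomorphisms $\wedge\colon N_W\otimes N_{W'}\to N_{W\perp W'}$, compatible with isometries. In these terms,
\begin{equation} \label{pointwise}
(\gamma\Phi)(y)=\gamma\big(\Phi(\gamma^{-1}y)\big)\qquad\text{and}\qquad(\Phi\wedge\Phi')(y+y')=\Phi(y)\wedge\Phi'(y').
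\end{equation}
No further information about $N_W$ will be needed.

Finally, the elements of $G(F_v)$ that act trivially on $I_v^*\oplus V_{0,v}$ form an abelian unipotent group. Its Pontryagin dual is the group of hermitian $k\times k$ matrices over $E_v$. It acts on $M_W$ by multiplying $\Phi(y)$ by the character corresponding to the Gram matrix $\Gram(y_v)$ of $y_v\in W_v^k$.
\end{se}

\begin{definition} \label{defcoef}
Let $W$ be a space of dimension $j\leq k$. Call a rational point $y\in I\otimes W=W^k$ \emph{non-degenerate} if its components span $W$. For such $y$, the \emph{coefficient} of $\Phi\in\M^j$ at $(W,y)$ is
$$c(\Phi;W,y)=\sum_{W'}\ \sum_{\gamma\colon W'\to W}(\gamma\Phi_{W'})(y)\ \in N_W,$$
where $\gamma$ runs through all isometries.
\end{definition}

The sum is finite. If $\gamma$ contributes, then $\gamma^{-1}$ sends the components of $y$ to vectors of prescribed norms in a fixed lattice of the definite space $W'$, and there are finitely many of those. Like $\theta(\Phi)$, the coefficients do not change when a component of $\Phi$ is moved by an isometry. So we may always assume that the spaces that occur in $\Phi$ are pairwise non-isometric.

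The next two propositions compare the vanishing of a form with the vanishing of its coefficients.

\begin{proposition} \label{down}
Let $\Phi\in\M^k$. If $\theta(\Phi)=0$, then all coefficients of $\Phi$ vanish.
\end{proposition}

\begin{proof}
Fix a space $W$ of dimension $k$ and a non-degenerate $y\in W^k$, that is, a basis of $W$. We may assume that the spaces $W'\neq W$ that occur in $\Phi$ are not isometric to $W$.

\medskip

\noindent\textbf{Reduction to a single space.} All these spaces are totally positive of the same dimension. By the Hasse principle, there is a finite set $\Sigma_0$ of finite places such that each $W'$ differs from $W$ at some place in $\Sigma_0$. For $v\in\Sigma_0$, choose a compact open neighbourhood $\Omega_v$ of $\Gram(y)$ that consists of Gram matrices of bases of $W_v$. Let $e$ be the operator that multiplies a function of $y'$ by the indicator of the condition
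$$\Gram(y'_v)\in\Omega_v\quad\text{for all }v\in\Sigma_0.$$
By \ref{mixed} and Fourier inversion, $e$ is given on all $M_{W'}$ simultaneously by integration against one compactly supported function on a unipotent subgroup of $G(\A_f)$. Hence $\theta(e\Phi)=0$. The operator $e$ kills the components $\Phi_{W'}$ with $W'\neq W$. It does not change $c(\Phi;W,y)$, since isometries preserve Gram matrices. So we may assume that $\Phi\in M_W$. Proposition \ref{rallis} now gives
\begin{equation} \label{weak}
\sum_{\gamma\in\U(W)}\langle\gamma\Phi,\Phi'\rangle=0\qquad\text{for all }\Phi'\in M_W.
\end{equation}

\medskip

\noindent\textbf{Removing denominators.} Let $\Lambda\subset W$ be the $\OO_E$-lattice with basis $y$. Choose a finite set $\Sigma$ of finite places outside of which $\Phi$ factors off the indicator function of $\Lambda_v^k$. Let $U\subset\prod_{v\in\Sigma}W_v^k$ be a compact open neighbourhood of $y$ that consists of bases. For a finite set $\Sigma'$ of finite places disjoint from $\Sigma$, put
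$$U_{\Sigma'}=U\times\prod_{v\in\Sigma'}(y+\varpi_v\Lambda_v^k)\times\prod_{v\notin\Sigma\cup\Sigma'}\Lambda_v^k,$$
where $\varpi_v$ is a uniformizer of $F_v$. Fix $s\in N_W$, and let $a_{\Sigma'}(\gamma)$ be the mean value of $\langle(\gamma\Phi)(y'),s\rangle$ over $y'\in U_{\Sigma'}$. By (\ref{weak}), the series $\sum_\gamma a_{\Sigma'}(\gamma)$ converges absolutely to zero.

Let $v\in\Sigma'$. In the variable at $v$, the function $\gamma\Phi$ is the indicator of $(\gamma\Lambda_v)^k$. Every point of $y+\varpi_v\Lambda_v^k$ is a basis of $\Lambda_v$. If such a point lies in $(\gamma\Lambda_v)^k$, then $\Lambda_v\subseteq\gamma\Lambda_v$, and equality holds because $\gamma$ preserves Haar measure. Therefore
$$a_{\Sigma'}(\gamma)=\begin{cases}a_\emptyset(\gamma)&\text{if }\gamma\Lambda_v=\Lambda_v\text{ for all }v\in\Sigma',\\ 0&\text{otherwise.}\end{cases}$$
Let $\Sigma'$ increase. Since $\sum_\gamma|a_\emptyset(\gamma)|<\infty$, we obtain
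\begin{equation} \label{Sarith}
\sum_{\gamma\in\Delta}a_\emptyset(\gamma)=0,\qquad\text{where }\Delta=\{\gamma\in\U(W):\gamma\Lambda_v=\Lambda_v\text{ for all }v\notin\Sigma\}.
\end{equation}

\medskip

\noindent\textbf{Conclusion.} If $\gamma\in\Delta$ and $\gamma\Phi$ does not vanish identically on $U_\emptyset$, then $\gamma^{-1}$ moves a basis in the compact set $U$ into a fixed compact set. So $\gamma$ lies in a fixed compact subset of the finite adelic unitary group of $W$. As $W$ is totally definite, there are only finitely many such $\gamma$. Shrink $U$ until these finitely many functions $\gamma\Phi$ are constant on $U_\emptyset$. Then (\ref{Sarith}) becomes
$$\sum_{\gamma\in\Delta}\langle(\gamma\Phi)(y),s\rangle=0.$$
For $\gamma\notin\Delta$ we have $(\gamma\Phi)(y)=0$, by the lattice argument above. Hence $\langle c(\Phi;W,y),s\rangle=0$ for all $s\in N_W$.
\end{proof}

\begin{proposition} \label{up}
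Let $\f\in\M^1$. If all coefficients of $\f$ vanish, then $\theta(\f)=0$.
\end{proposition}

\begin{proof}
We can treat each isometry class of lines separately, so assume that $\f\in M_\ell$. Identify $I\otimes\ell$ with $E^k$ and $\U(\ell)$ with $E^1$. For $u\in E^1$, put
$$g_u(y)=\langle(u\f)(y),\f(y)\rangle.$$
By Proposition \ref{rallis}, the squared norm of $\theta(\f)$ is $\sum_u\int g_u$. By hypothesis, $\sum_ug_u(y)=0$ for every non-zero $y\in E^k$. We pass from the second sum to the first by averaging over lattice points.

Choose an integer $m\geq 1$ such that $\f$ is supported in the closure of $\Lambda=m^{-1}\OO_E^k$. The functions $g_u$ are uniformly bounded, and $g_u$ is supported in the closure of $\fa_u\Lambda$, where $\fa_u=\OO_E\cap u\OO_E$. For $R>0$, put
$$A_R(u)=R^{-2dk}\sum_{y\in\Lambda,\ 0<\|y\|\leq R}g_u(y),$$
where $\|\cdot\|$ is a Euclidean norm on $E^k\otimes_\Q\R$. The function $g_u$ is periodic on $\Lambda$. So as $R\to\infty$, $A_R(u)$ tends to $\kappa\int g_u$, for a constant $\kappa>0$ that does not depend on $u$.

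A non-zero element of $\fa_u$ has absolute norm at least $\mathrm{N}\fa_u$. Hence the non-zero vectors of $\fa_u\Lambda$ have length at least a constant times $(\mathrm{N}\fa_u)^{1/2d}$. Packing disjoint balls around them, we find
$$|A_R(u)|\leq C\,(\mathrm{N}\fa_u)^{-k},$$
with $C$ independent of $u$ and $R$. Since $u\OO_E=\fa_u\bar{\fa}_u^{-1}$ and all conjugates of $u$ have absolute value one, $\fa_u$ determines $u$ up to a root of unity. As $k\geq 2$, the series $\sum_u(\mathrm{N}\fa_u)^{-k}$ converges, by comparison with $\zeta_E(k)$. Dominated convergence now gives
$$\kappa\sum_u\int g_u=\lim_{R\to\infty}\sum_uA_R(u)=0.$$
\end{proof}

\section{A leading term argument: proof of Theorem \ref{wedge}} \label{leading}

It remains to exhibit a non-zero coefficient of a product. Such a coefficient is a sum over all ways of cutting a space into orthogonal lines, and we have no control over cancellation between unrelated decompositions. We will choose the point $y$ so that all decompositions that contribute have a line in common, and then use induction.

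\begin{se} \label{product}
An isometry from an orthogonal sum of $j$ lines onto $W$ is the same thing as an ordered decomposition $W=\ell_1\perp\dots\perp\ell_j$, together with an isometry from the $i$-th line onto $\ell_i$ for each $i$. So by (\ref{pointwise}), for $\f_1,\dots,\f_j\in\M^1$ and non-degenerate $y\in I\otimes W$,
\begin{equation} \label{prod}
c(\f_1\wedge\dots\wedge\f_j;W,y)=\sum_{W=\ell_1\perp\dots\perp\ell_j}c(\f_1;\ell_1,y_1)\wedge\dots\wedge c(\f_j;\ell_j,y_j).
\end{equation}
Here $y_i$ is the projection of $y$ to $I\otimes\ell_i$, which is non-zero. By graded commutativity, the expression (\ref{prod}) is alternating in $\f_1,\dots,\f_j$.
\end{se}

\begin{definition}
Let $J\subseteq I$ be an $E$-subspace. A \emph{pair over $J$} is a pair $(\ell,y)$, where $\ell$ is a line and $0\neq y\in J\otimes\ell$. We say that $\f\in\M^1$ \emph{vanishes over $J$} if $c(\f;\ell,y)=0$ for all pairs over $J$. Elements of $\M^1$ are \emph{independent over $J$} if no non-trivial linear combination of them vanishes over $J$.
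\end{definition}

\begin{lemma} \label{spread}
Let $J'\subsetneq J\subseteq I$ be subspaces. If $\f\in\M^1$ does not vanish over $J$, then it has a non-zero coefficient at a pair over $J$ that is not a pair over $J'$.
\end{lemma}

\begin{proof}
We may suppose that $c(\f;\ell,y)\neq 0$ with $y\in J'\otimes\ell$. Choose $z\in J\otimes\ell$ outside $J'\otimes\ell$. There is a linear form $\alpha$ on $I$ whose extension $I\otimes\ell\to\ell$ satisfies $\alpha(z)=0$ and $\alpha(y)\neq 0$.

Let $m$ be an integer. If an isometry $\gamma$ contributes to the coefficient at $y+mz$, then $\gamma^{-1}(y+mz)$ lies in a fixed lattice. Applying $\alpha$, we see that $\gamma^{-1}\alpha(y)$ lies in a fixed lattice. This confines $\gamma$ to a finite set that does not depend on $m$. Since $\f$ is locally constant, it follows that $c(\f;\ell,y+mz)=c(\f;\ell,y)$ for all sufficiently divisible $m\neq 0$.
\end{proof}

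\begin{proposition} \label{lead}
Let $J\subseteq I$ be a subspace of dimension $j\geq 1$, and let $\f_1,\dots,\f_j\in\M^1$ be independent over $J$. Then there exist a space $W$ of dimension $j$ and a non-degenerate $y\in J\otimes W$ such that
$$c(\f_1\wedge\dots\wedge\f_j;W,y)\neq 0.$$
\end{proposition}

\begin{proof}
For $j=1$ this is the hypothesis. Let $j\geq 2$, and let $P$ be the span of the $\f_i$. Since (\ref{prod}) is alternating, we are free to change the basis of $P$.

\medskip

\noindent\textbf{The choice of a hyperplane.} Consider the linear forms $\f\mapsto\lambda(c(\f;\ell,y))$ on $P$, where $(\ell,y)$ is a pair over $J$ and $\lambda$ is a linear form on $N_\ell$. By hypothesis they span the dual of $P$. Choose $j-1$ linearly independent ones. Each of the corresponding points $y$ is a pure tensor, so all $j-1$ pairs are pairs over a single hyperplane $J'\subset J$. Thus
$$P_0=\{\f\in P:\f\text{ vanishes over }J'\}$$
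has dimension at most one.

Let $\alpha$ be a linear form on $J$ with kernel $J'$. For a space $(W,b)$ and $y\in J\otimes W$, we have $\alpha(y)\in W$. Define the \emph{weight} of $y$ to be
$$w(y)=\tr_{F/\Q}\,b(\alpha(y),\alpha(y)).$$
The weight is additive over orthogonal decompositions of $W$. Since $W$ is totally positive, $w(y)\geq 0$, with equality if and only if $\alpha(y)=0$.

Up to isometry, a pair at which an element of $P$ has a non-zero coefficient consists of one of finitely many lines and a point of a fixed lattice. So the weights of such pairs over $J$ are rational numbers with bounded denominator, and every non-empty set of them has a minimum.

\medskip

\noindent\textbf{The choice of a line.} We select a pair $(\ell_0,y_0)$ over $J$, of weight $w_0>0$, as follows.
\begin{enumerate}
\item[(1)] If $P_0=0$, consider the pairs of positive weight at which some element of $P$ has a non-zero coefficient. They exist by Lemma \ref{spread}. Let $(\ell_0,y_0)$ be one of least weight, and let $\f_j\in P$ have a non-zero coefficient there.
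\item[(2)] If $P_0\neq 0$, let $\f_j$ span $P_0$. Let $(\ell_0,y_0)$ have least weight among the pairs at which $\f_j$ has a non-zero coefficient. This weight is positive because $\f_j$ vanishes over $J'$.
\end{enumerate}
In both cases, choose a linear form $\lambda$ on $N_{\ell_0}$, and complete $\f_j$ to a basis of $P$, in such a way that
\begin{equation} \label{normal}
\lambda(c(\f_j;\ell_0,y_0))=1\qquad\text{and}\qquad\lambda(c(\f_i;\ell_0,y_0))=0\quad\text{for }i<j.
\end{equation}
The span of $\f_1,\dots,\f_{j-1}$ meets $P_0$ trivially, so these elements are independent over $J'$. By induction, there are a space $W'$ of dimension $j-1$ and a non-degenerate $y'\in J'\otimes W'$ with
$$c':=c(\f_1\wedge\dots\wedge\f_{j-1};W',y')\neq 0.$$
Put $W=W'\perp\ell_0$ and $y=y'+y_0$. Then $\alpha(y)=\alpha(y_0)$ spans $\ell_0$. The span of the components of $y$ therefore contains $\ell_0$, and it projects onto $W'$. So $y$ is non-degenerate, and $w(y)=w_0$.

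\medskip

\noindent\textbf{The terms that survive.} Suppose that the decomposition $W=\ell_1\perp\dots\perp\ell_j$ gives a non-zero term in (\ref{prod}). We have
$$w(y_1)+\dots+w(y_j)=w_0.$$
In case (1), every positive $w(y_i)$ is at least $w_0$. In case (2), $w(y_j)\geq w_0$. In either case, exactly one index $i$ has $w(y_i)>0$. Then $\alpha(y)=\alpha(y_i)$ lies in $\ell_i$, which forces $\ell_i=\ell_0$. The other lines form an ordered decomposition of $W'$. Applying (\ref{prod}) to $W'$, we get
$$c(\f_1\wedge\dots\wedge\f_j;W,y)=\sum_{i=1}^j(-1)^{j-i}\,c\Big(\bigwedge_{l\neq i}\f_l;W',y'\Big)\wedge c(\f_i;\ell_0,y_0).$$
Now identify $N_W$ with $N_{W'}\otimes N_{\ell_0}$ and apply $\mathrm{id}\otimes\lambda$. By (\ref{normal}), the result is $c'$, which is non-zero.
\end{proof}

\begin{theorem}[= Theorem \ref{wedge}] \label{wedge2}
Let $2\leq k\leq n/2$. If $\omega_1,\dots,\omega_k$ are linearly independent $1$-forms of the same type, then $\omega_1\wedge\dots\wedge\omega_k\neq 0$.
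\end{theorem}

\begin{proof}
Write $\omega_i=\theta(\f_i)$ with $\f_i\in\M^1$. By Proposition \ref{up}, the $\f_i$ are independent over $I$. By Proposition \ref{lead} with $J=I$, their product has a non-zero coefficient. By Proposition \ref{down} and (\ref{mult}),
$$\omega_1\wedge\dots\wedge\omega_k=\theta(\f_1\wedge\dots\wedge\f_k)\neq 0.$$
\end{proof}

\section{Varieties dominated by a ball quotient: proof of Theorem \ref{irreg}}

\begin{theorem}[= Theorem \ref{irreg}] \label{irreg2}
Let $\Gamma\subset\PU(n,1)$ be a congruence lattice of simplest type, and let $f\colon X_\Gamma\dashrightarrow Z$ be a dominant rational map to a smooth projective variety of dimension $r\geq 1$. If $n\geq 2r+2$, then $q(Z)\leq 2^{d-1}r$.
\end{theorem}

\begin{proof}
The space $f^*H^0(Z,\Omega^1_Z)$ has dimension $q(Z)$. By Corollary \ref{graded}, it has a basis of forms that each have a type. If $q(Z)>2^{d-1}r$, then $r+1$ of these forms have the same type. Their wedge product is non-zero by Theorem \ref{wedge2}. But it is pulled back from a variety of dimension $r$, a contradiction.
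\end{proof}

For Picard modular varieties, the same argument restricts maps to abelian varieties.

\begin{corollary}
Suppose that $d=1$ and $n\geq 4$. If $f\colon X_\Gamma\dashrightarrow A$ is a rational map to an abelian variety whose image lies in no translate of a proper abelian subvariety, then
$$\dim f(X_\Gamma)\geq\min\{\dim A,\lfloor n/2\rfloor\}.$$
In particular, $f$ is dominant if $\dim A\leq n/2$.
\end{corollary}

\begin{proof}
We may assume $A\neq 0$. Let $Z$ be a resolution of the closure of the image, and let $r=\dim Z$. Then $r\geq 1$ and $q(Z)\geq\dim A$. If $r<\lfloor n/2\rfloor$, then Theorem \ref{irreg2} gives $q(Z)\leq r$.
\end{proof}

\section{Free quotients: proof of Theorem \ref{cork}}

\begin{se} \label{cat}
We use Catanese's isotropic subspace theorem (\cite{Catanese}, Theorem 1.10). Let $X$ be a compact K\"ahler manifold, and suppose that the cup product vanishes identically on a subspace of $H^1(X,\C)$ of dimension $s\geq 2$. Then $X$ maps holomorphically onto a curve of genus at least $s$. A surjection from $\pi_1(X)$ onto a free group of rank $s$ provides such a subspace, because a free group has no cohomology in degree two.
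\end{se}

\begin{theorem}[= Theorem \ref{cork}] \label{cork2}
For $n\geq 4$, every congruence lattice $\Gamma\subset\PU(n,1)$ of simplest type has corank at most $2^{d-1}$.
\end{theorem}

\begin{proof}
Let $\rho$ be a surjection from $\Gamma$ onto a free group of rank $s\geq 2$. A subgroup of finite index in that free group is free of rank at least $s$. So we may replace $\Gamma$ by a neat congruence subgroup. Then $X_\Gamma$ is smooth, with fundamental group $\Gamma$.

If $d\geq 2$, put $X=X_\Gamma$. If $d=1$, let $X$ be the toroidal compactification, which is smooth and projective \cite{AMRT}. We claim that $\rho$ factors through $\pi_1(X)$. The kernel of $\Gamma\to\pi_1(X)$ is normally generated by small loops around the boundary divisors. Such a loop lies in the centre of a cusp subgroup $\Pi$, which is a lattice in the real Heisenberg group of dimension $2n-1$. Nilpotent subgroups of a free group are cyclic, so $\rho$ kills $[\Pi,\Pi]$. This subgroup has finite index in the centre of $\Pi$, and free groups have no torsion. Hence $\rho$ kills the loop, which proves the claim.

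By \ref{cat}, $X$ maps onto a curve of genus at least $s$. Theorem \ref{irreg2} with $r=1$ now gives $s\leq 2^{d-1}$.
\end{proof}

\begin{corollary}[= Corollary \ref{picard}] \label{picard2}
Let $\Gamma$ be a non-uniform congruence lattice in $\PU(n,1)$, with $n\geq 4$. Then $X_\Gamma$ has no non-constant rational map to a curve of genus at least two. Every homomorphism from $\Gamma$ to a free group, or to the fundamental group of a closed orientable surface of genus at least two, has cyclic image.
\end{corollary}

\begin{proof}
Such a lattice is of simplest type with $d=1$, so the first statement follows from Theorem \ref{irreg2}. A non-cyclic subgroup of one of the target groups is either a non-abelian free group or again a surface group of genus at least two. In both cases it surjects onto a free group of rank two, which Theorem \ref{cork2} forbids.
\end{proof}

\section{Discussion of the hypotheses}

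\begin{example}
Some lower bound on the dimension is necessary. Hirzebruch's $(\Z/5\Z)^5$-cover of the quintic del Pezzo surface is a ball quotient \cite{Hirzebruch}. Its fundamental group is a congruence lattice attached to $E=\Q(\zeta_5)$ (compare \cite{YY}), so $2^{d-1}=2$. But the surface maps onto the Fermat quintic, which has genus $6$.

In our proof, the inequality $n\geq 2k$ enters twice. It makes the series in Proposition \ref{rallis} converge absolutely, and it provides the isotropic subspaces in \ref{mixed}. We do not know whether it is optimal for Theorem \ref{wedge}.
\end{example}

\begin{remark}
A product of forms of different types is a theta lift from a hermitian space that is indefinite at some infinite place. In that case, the sum in Definition \ref{defcoef} need not be finite, and the weight in Proposition \ref{lead} is no longer positive. The method says nothing about such products, and this is the origin of the factor $2^{d-1}$.
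\end{remark}

\begin{remark}
The congruence hypothesis is needed for Theorem \ref{liu}. It is a real restriction: a lattice with positive first Betti number has non-congruence subgroups of finite index. So Corollary \ref{picard} does not decide whether a Picard modular group in dimension $n\geq 4$ has \emph{some} subgroup of finite index with a non-abelian free quotient. It shows that such a subgroup cannot contain a congruence subgroup.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMRT}
Avner Ash, David Mumford, Michael Rapoport and Yung-Sheng Tai, \emph{Smooth compactifications of locally symmetric varieties}, second ed., Cambridge University Press, Cambridge, 2010.

\bibitem{BMM}
Nicolas Bergeron, John Millson and Colette Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. \textbf{216} (2016), 1--125.

\bibitem{BW}
Armand Borel and Nolan Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., Providence, RI, 2000.

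\bibitem{Catanese}
Fabrizio Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem{Clozel}
Laurent Clozel, \emph{Produits dans la cohomologie holomorphe des vari\'et\'es de Shimura}, J. Reine Angew. Math. \textbf{430} (1992), 69--83; part II, ibid. \textbf{444} (1993), 1--15.

\bibitem{Deraux}
Martin Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata \textbf{150} (2011), 377--389.

\bibitem{Eyssidieux}
Philippe Eyssidieux, \emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, preprint arXiv:1805.00767 (2018).

\bibitem{GR}
Stephen Gelbart and Jonathan Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $\U(3)$}, Invent. Math. \textbf{105} (1991), 445--472.

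\bibitem{Hirzebruch}
Friedrich Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic and geometry, Vol.~II, Progr. Math., vol.~36, Birkh\"auser, Boston, 1983, pp.~113--140.

\bibitem{Howe}
Roger Howe, \emph{Automorphic forms of low rank}, in: Noncommutative harmonic analysis and Lie groups, Lecture Notes in Math., vol.~880, Springer, Berlin, 1981, pp.~211--248.

\bibitem{Ichino}
Atsushi Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. \textbf{255} (2007), 721--729.

\bibitem{Kazhdan}
David Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{KoziarzMok}
Vincent Koziarz and Ngaiming Mok, \emph{Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations}, Amer. J. Math. \textbf{132} (2010), 1347--1363.

\bibitem{Kudla}
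Stephen S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994), 361--401.

\bibitem{Li}
Jian-Shu Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. \textbf{428} (1992), 177--217.

\bibitem{Liu}
Yifeng Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula} (with an appendix by Chao Li and Yihang Zhu), Camb. J. Math. \textbf{9} (2021), 1--147.

\bibitem{Livne}
Ron Livn\'e, \emph{On certain covers of the universal elliptic curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem{LIP}
Claudio Llosa Isenrich and Pierre Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. \textbf{235} (2024), 233--254.

\bibitem{Lubotzky}
Alexander Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996), 71--82.

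\bibitem{MVW}
Colette Moeglin, Marie-France Vign\'eras and Jean-Loup Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math., vol.~1291, Springer, Berlin, 1987.

\bibitem{Rallis}
Stephen Rallis, \emph{Injectivity properties of liftings associated to Weil representations}, Compositio Math. \textbf{52} (1984), 139--169.

\bibitem{Shimura}
Goro Shimura, \emph{Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan \textbf{31} (1979), 561--592.

\bibitem{Venkataramana}
T.~N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. \textbf{125} (2001), 221--253.

\bibitem{Weil}
Andr\'e Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965), 1--87.

\bibitem{YY}
Tadashi Yamazaki and Masaaki Yoshida, \emph{On Hirzebruch's examples of surfaces with $c_1^2=3c_2$}, Math. Ann. \textbf{266} (1984), 421--431.

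\end{thebibliography}

\end{document}
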